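\documentclass[12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{{\bf 1}}

\begin{document}
\begin{frontmatter}

\title{On occupation times and persistence of the 4-dimensional voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\{\eta_t\}_{t\geq0}$ be the nearest-neighbour voter model on $\ZZ^d$, started from the product measure with density $\rho$. Write $A_t$ for the fraction of $[0,t]$ during which the origin holds opinion $1$. Bramson, Cox and Griffeath (1988) showed that in the critical dimension $d=4$ the large deviations of $A_t$ have speed $t/\log t$, but left the exact rate open. We prove a full large deviation principle, with rate function
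$$I(\alpha)=\frac{\pi^2}{4\gamma}\big(\arcsin\sqrt\alpha-\arcsin\sqrt\rho\big)^2,$$
where $\gamma$ is the escape probability of simple random walk. We also show that the origin never sees opinion $1$ during $[0,t]$ with probability $\exp\{-(I(0)+o(1))t/\log t\}$. Along the way we prove that a single opinion reaches a distant site $x$ with probability asymptotic to $(4\gamma|x|^2\log|x|)^{-1}$. This confirms a conjecture of Merle (2008) for the nearest-neighbour model and supplies the constant.
\end{abstract}

\end{frontmatter}

\section{Introduction and Main results}
\subsection{Introduction}

The voter model $\{\eta_t\}_{t\geq0}$ is a Markov process on $\{0,1\}^{\ZZ^d}$, constructed as follows. Put $p(x,y)=1/(2d)$ if $|x-y|=1$, and $p(x,y)=0$ otherwise. Every ordered pair $(x,y)$ of neighbours carries an independent Poisson clock of rate $p(x,y)$. When this clock rings, $x$ adopts the opinion of $y$, and we speak of a ring at $x$. Under $\PP_\rho$ the initial opinions are independent of the clocks and of each other, and equal $1$ with probability $\rho\in(0,1)$. We write $\PP$ for events that involve only the clocks.

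Following the opinion of $x$ at time $t$ backwards through the rings gives the ancestral line of $(x,t)$. These lines are coalescing simple random walks with jump rate one; see \cite{Liggett}. Let $\xi^x_t$ be the set of sites whose ancestral line, started at time $t$, is at $x$ at time $0$. The clusters $\xi^x_t$, $x\in\ZZ^d$, are disjoint, and each of them is a voter model started from a single $1$. Define
$$A_t:=\frac1t\int_0^t\eta_s(0)\,ds,\qquad N_t:=\#\{x:\ 0\in\xi^x_s\text{ for some }s\leq t\}.$$
Thus $N_t$ counts the initial voters whose opinions have visited the origin. The probability that the origin stays free of $1$'s, called the persistence probability, is
\begin{equation}\label{dual}
\PP_\rho\big(\eta_s(0)=0\text{ for all }s\leq t\big)=\EE\big[(1-\rho)^{N_t}\big].
\end{equation}

The study of $A_t$ began with Cox and Griffeath \cite{CG}, who proved a law of large numbers and a central limit theorem for $d\geq2$. Bramson, Cox and Griffeath \cite{BCG} then showed that for $d\geq3$, $\alpha\in(\rho,1)$ and large $t$,
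\begin{equation}\label{bcg}
e^{-Ca_t}\leq\PP_\rho(A_t\geq\alpha)\leq e^{-ca_t},\qquad
a_t=\begin{cases}\sqrt t,&d=3,\\ t/\log t,&d=4,\\ t,&d\geq5,\end{cases}
\end{equation}
with constants $0<c<C<\infty$. So $d=4$ is the critical dimension. Exact computations were available for systems of independent particles, but the interaction prevented them here. For $d=2$, Maillard and Mountford \cite{MM} later proved that the speed is $\log t$ for $\alpha<1$ and $\log^2t$ for the persistence probability. Their results also concern orders of magnitude.

Persistence has been studied in the physics literature as well \cite{BFK,HG}. By non-rigorous path integral methods, Howard and Godr\`eche \cite{HG} predicted a decay $\exp\{-f_4(q)t/\log t\}$ for the model with $q$ opinions in $d=4$. To our knowledge, the existence of such a constant has not been proved, either for persistence or in (\ref{bcg}).

A related question concerns the hitting probability
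$$h(x):=\PP(0\in\xi^x_t\text{ for some }t\geq0)=\PP(x\in\xi^0_t\text{ for some }t\geq0).$$
Merle \cite{Merle} obtained the following results.

\medskip
\noindent(i) For $d=2,3$, he found the exact asymptotics of $h$ from the super-Brownian limit of the voter model \cite{BCL,CDP}.

\noindent(ii) For $d\geq5$, he showed that $h(x)$ has order $|x|^{2-d}$.

\noindent(iii) For $d=4$, he proved $h(x)\geq c/(|x|^2\log|x|)$ and conjectured a matching upper bound.
\medskip

For critical branching systems the 4-dimensional picture is much clearer. See Iscoe and Lee \cite{IL} for large deviations of occupation times, Zhu \cite{Zhu} for hitting probabilities, and Chen and Lin \cite{ChenLin} for a recent Yaglom theorem. These works rely on the independence of different families, which the voter model lacks.

This article settles three questions in $d=4$. We find the rate function behind (\ref{bcg}), we compute the persistence constant, and we prove Merle's conjecture in a sharp form. The second result rests on the method by which Zhang \cite{Zhang} proved R\'ev\'esz's conjecture on empty balls of planar branching random walks.

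\subsection{Main results}

From now on $d=4$. Let $\gamma$ be the probability that simple random walk on $\ZZ^4$ never returns to its starting point, and set
$$I(\alpha):=\frac{\pi^2}{4\gamma}\big(\arcsin\sqrt\alpha-\arcsin\sqrt\rho\big)^2,\qquad\alpha\in[0,1].$$

\begin{theorem}\label{thldp}
Let $\rho\in(0,1)$. For every closed set $F$ and every relatively open set $O$ in $[0,1]$,
\begin{align*}
\limsup_{t\to\infty}\frac{\log t}{t}\log\PP_\rho(A_t\in F)&\leq-\inf_FI,\\
\liminf_{t\to\infty}\frac{\log t}{t}\log\PP_\rho(A_t\in O)&\geq-\inf_OI.
\end{align*}
\end{theorem}

\begin{remark}
In particular, both constants in (\ref{bcg}) can be taken to be $I(\alpha)+o(1)$ when $d=4$. An arcsine rate function was found by Chang, Landim and Lee \cite{CLL} for the symmetric exclusion process in its critical dimension $d=2$. That process is reversible with product invariant measures. The voter model has neither property.
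\end{remark}

The next theorem treats the event that no $1$ visits the origin at all.

\begin{theorem}\label{thpers}
For every $\rho\in(0,1)$,
$$\lim_{t\to\infty}\frac{\log t}{t}\log\PP_\rho\big(\eta_s(0)=0\text{ for all }s\leq t\big)=-\frac{\pi^2}{4\gamma}\big(\arcsin\sqrt\rho\big)^2.$$
\end{theorem}

\begin{remark}
With $q\geq2$ equally likely initial opinions, the origin keeps its opinion up to time $t$ with probability $\EE[q^{1-N_t}]$. By (\ref{dual}), the decay predicted in \cite{HG} therefore holds, with
$$f_4(q)=\frac{\pi^2}{4\gamma}\big(\arccos q^{-1/2}\big)^2.$$
For two opinions the constant is $\pi^4/(64\gamma)$.
\end{remark}

\begin{remark}
Theorem \ref{thpers} is not a formal consequence of Theorem \ref{thldp}, because $\{0\}$ is not open. Indeed, in $d=2$ the two problems have different speeds \cite{MM}.
\end{remark}

The delicate half of Theorem \ref{thpers} is thus the lower bound, where one must pass from few visits to no visit. Zhang \cite{Zhang} met this obstacle for empty balls. He stepped back a short time, discarded distant particles by a displacement estimate, and bounded the effect of nearby particles by their mass times a uniform survival probability. We run this argument in each of many short time windows, under a tilted measure that makes the density near the origin small. It shows that few families of $1$'s reach the origin. We then remove these families by thinning the initial configuration.

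The role of the survival probability is played by the following estimate.

\begin{theorem}\label{thhit}
We have
$$\lim_{|x|\to\infty}|x|^2\log|x|\;h(x)=\frac1{4\gamma}.$$
\end{theorem}

\begin{remark}
Two further ideas are borrowed. Theorem \ref{thhit} uses the way van den Berg and Kesten \cite{BK1,BK2} justified the rate equation for coalescing walks. Theorem \ref{thldp} uses exponential tilting as in Kipnis, Olla and Varadhan \cite{KOV}, in the logarithmic radial coordinate of \cite{CLL}. We treat only the nearest-neighbour kernel, and we do not obtain the large deviation constants in other dimensions.
\end{remark}

Section \ref{sechit} proves Theorem \ref{thhit}, together with the displacement estimate and a bound on $\EE[N_t]$. Section \ref{secldp} constructs the tilted measure and proves Theorem \ref{thldp}. Section \ref{secpers} combines these results to prove Theorem \ref{thpers}.

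\section{Proof of Theorem \ref{thhit}: Hitting Probability}\label{sechit}

We start with notation. Put $Pg(x):=\sum_yp(x,y)g(y)$, $Lg:=Pg-g$ and $P_s:=e^{sL}$. Let $\{S_s\}_{s\geq0}$ be the corresponding walk started at $0$, let $p_s$ be the law of $S_s$, and let $G:=\int_0^\infty p_s\,ds$. Then $LG=-\delta_0$. We write $B(a):=\{x:|x|\leq a\}$ and $\langle f,g\rangle:=\sum_xf(x)g(x)$, and we identify sets with their indicators. The $\sigma$-field $\F_s$ is generated by $\eta_0$ and the clocks up to time $s$. Constants $c,C$ may change from line to line.

The following random walk estimates are standard; see \cite[Chapters 2 and 4]{LL}:
\begin{gather}
G(x)=\frac{2}{\pi^2|x|^2}+O(|x|^{-4}),\qquad \|p_s\|_\infty\leq\frac{C}{(1+s)^2},\label{green}\\
\|p_s(\cdot+x)-p_s\|_1\leq\frac{C|x|}{\sqrt s},\label{grad}\\
\PP\Big(\sup_{s\leq\tau}|S_s|\geq a\Big)\leq Ce^{-c\min\{a,\,a^2/\tau\}}.\label{tail}
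\end{gather}
We also fix a smooth function $\chi:\mathbb R^4\to[0,1]$ that equals $1$ on $\{|y|\leq1/4\}$ and vanishes on $\{|y|\geq1/2\}$.

In a configuration $\eta$, the site $x$ flips at rate
$$\Gamma(x,\eta):=\sum_yp(x,y)\ind_{\{\eta(x)\neq\eta(y)\}}\leq\eta(x)+P\eta(x).$$
For bounded $g$, the process $\langle g,\xi^x_s\rangle-\int_0^s\langle Lg,\xi^x_r\rangle dr$ is a martingale with predictable quadratic variation $\int_0^s\sum_zg(z)^2\Gamma(z,\xi^x_r)dr$. Moreover,
\begin{equation}\label{rate}
\EE[\xi^x_s(z)]=p_s(z-x),\qquad\EE[\Gamma(z,\xi^x_s)]\leq(p_s+Pp_s)(z-x).
\end{equation}

Our first lemma is the displacement estimate.

\begin{lemma}\label{lemdisp}
Let $V(a,\tau)$ be the number of times $s\in(0,\tau]$ at which there is a ring at the origin and the ancestral line of $(0,s)$ leaves $B(a)$. For $a\geq2$,
$$\EE[V(a,\tau)]\leq C\tau e^{-c\min\{a,\,a^2/\tau\}}.$$
\end{lemma}
\begin{proof}
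Rings at the origin occur at rate one. After such a ring, the line continues backwards as a random walk started at a neighbour of the origin. Now apply (\ref{tail}).
\end{proof}

Next we record that distinct clusters are negatively correlated. Inequalities of this kind are due to Arratia \cite{Arratia} and van den Berg and Kesten \cite{BK2}. Let $E_x$ be the event that $0\in\xi^x_s$ for some $s\geq0$.

\begin{lemma}\label{lemneg}
Let $x_1,\dots,x_k$ be distinct. Suppose that each $F_i$ is either $\ind_{E_{x_i}}$ or a nonnegative increasing function of $\xi^{x_i}_T$. Then $\EE[\prod_iF_i]\leq\prod_i\EE[F_i]$.
\end{lemma}
\begin{proof}
By monotone convergence, we may assume that the $F_i$ are bounded and that $E_{x_i}$ is replaced by the event of a visit before a finite time. The bounded martingales $M^i_s:=\EE[F_i|\F_s]$ have finite variation and jump only when $\xi^{x_i}$ does. Since the voter model is monotone in its initial state, $\Delta M^i\geq0$ when the cluster gains a site and $\Delta M^i\leq0$ when it loses one.

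A ring changes at most two clusters. If it changes two, say the $i$-th and the $j$-th, then one gains and the other loses. By the product rule, $\prod_iM^i$ is a martingale plus a sum of terms
$$\Delta M^i_s\,\Delta M^j_s\prod_{l\neq i,j}M^l_{s-}\leq0.$$
Hence it is a supermartingale.
\end{proof}

Let $S'$ be a walk independent of $S$, started at a uniformly chosen neighbour of $0$. Let $\tau_*$ be the first time at which $S$ and $S'$ meet, and put
$$K_T(a,b):=\PP(S_T=a,\ S'_T=b,\ \tau_*>T).$$

\begin{lemma}\label{lempair}
For $T\geq4$, we have $\sum_{a,b}|K_T(a,b)-\gamma p_T(a)p_T(b)|\leq CT^{-1/4}$.
\end{lemma}
\begin{proof}
We have $\PP(\tau_*=\infty)=\gamma$. Let $T_0=\sqrt T$. After meeting, the two walks stay together for a time of mean $1/2$. So (\ref{green}) gives
$$\PP(T_0<\tau_*<\infty)\leq C\int_{T_0}^\infty s^{-2}ds=C/T_0.$$
Up to an error $C/T_0$, we may therefore replace both $\{\tau_*>T\}$ and $\{\tau_*=\infty\}$ by $\{\tau_*>T_0\}$. Given the paths up to time $T_0$, the endpoints $S_T,S'_T$ are independent, with laws $p_{T-T_0}(\cdot-S_{T_0})$ and $p_{T-T_0}(\cdot-S'_{T_0})$. By (\ref{grad}), the expected $\ell^1$-distance of each of these laws from $p_T$ is at most $C\sqrt{T_0/T}=CT^{-1/4}$.
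\end{proof}

Let $h_s(x)$ be the probability that $\xi^x$ visits the origin by time $s$. The lower bound in the next lemma is Merle's \cite{Merle}; we include its short proof.

\begin{lemma}\label{lemapriori}
For $x\neq0$,
\begin{equation}\label{heq}
Lh(x)=\sum_yp(x,y)\PP(E_x\cap E_y),\qquad\partial_sh_s(x)\leq Lh_s(x).
\end{equation}
Moreover, $h(x)\leq G(x)$ and $|Lh(x)|\leq C(1+|x|)^{-4}$ for all $x$, and $h(x)\geq c/(|x|^2\log|x|)$ for $|x|\geq2$.
\end{lemma}
\begin{proof}
The cluster $\{x\}$ dies at rate $1$ and becomes $\{x,y\}$ at rate $p(x,y)$. Started from $\{x,y\}$, it evolves as $\xi^x\cup\xi^y$. Hence $2h(x)=\sum_yp(x,y)\PP(E_x\cup E_y)$, which is the first relation in (\ref{heq}). In the same way, $\partial_sh_s(x)\leq-2h_s(x)+\sum_yp(x,y)(h_s(x)+h_s(y))$, which is the second.

Let $\Theta:=\int_0^\infty\xi^x_s(0)ds$, so that $\EE[\Theta]=G(x)$. Once the origin belongs to $\xi^x$, it remains there at least until the next ring at the origin. Thus $\EE[\Theta]\geq h(x)$. Lemma \ref{lemneg} and (\ref{heq}) now give $0\leq Lh\leq h\,Ph\leq C|x|^{-4}$ away from the origin.

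Finally, $\langle G,\xi^x_s\rangle+\int_0^s\xi^x_r(0)dr$ is a martingale. By (\ref{rate}), the inequality $PG\leq G$ and Fatou's lemma,
$$\EE[\Theta^2]\leq G(x)^2+2\sum_zG(z)^2G(z-x)\leq C|x|^{-2}\log|x|.$$
The Cauchy--Schwarz inequality yields $h(x)\geq G(x)^2/\EE[\Theta^2]$.
\end{proof}

We can now close the equation (\ref{heq}).

\begin{proposition}\label{propeq}
There is a constant $C_0$ such that
$$|Lh(x)-\gamma h(x)^2|\leq C_0|x|^{-17/4}\qquad\text{for all }x\neq0.$$
\end{proposition}
\begin{proof}
We may assume that $r:=|x|$ is large. Put $T=r^{3/2}$. By (\ref{tail}), a walk travels a distance $r/4$ before time $T$ with probability at most $Ce^{-c\sqrt r}$. Hence, for $k\in\{2,4\}$,
\begin{equation}\label{local}
P_s\big[(1+|\cdot|)^{-k}\big](z)\leq Cr^{-k},\qquad s\leq T,\ |z-x|\leq2.
\end{equation}

Let $Z_a$ be the indicator that $(a,T)$ lies on the ancestral line of $(0,s)$ for some $s\geq T$. The family $\{Z_a\}$ is independent of $\F_T$ and has the same law as $\{\ind_{E_a}\}$. Set $Y_z:=\sum_{a\in\xi^z_T}Z_a$, and let $y$ be a neighbour of $x$. The event $E_x\cap E_y$ contains $\{Y_xY_y\geq1\}$. On their difference, one of the two clusters visits the origin before time $T$, so $V(r-2,T)\geq1$. By Lemma \ref{lemdisp},
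\begin{equation}\label{step1}
\PP(E_x\cap E_y)=\PP(Y_xY_y\geq1)+O(r^{-5}).
\end{equation}

We next replace this probability by an expectation. For integers $i,j\geq0$,
$$0\leq ij-\ind_{\{ij\geq1\}}\leq i(i-1)j+ij(j-1).$$
Applying Lemma \ref{lemneg} first to the $Z_a$ and then to the two clusters, we get
$$\EE[Y_x(Y_x-1)Y_y]\leq\EE\big[\langle h,\xi^x_T\rangle^2\langle h,\xi^y_T\rangle\big]\leq\EE\big[\langle h,\xi^x_T\rangle^2\big]P_Th(y).$$
The process $s\mapsto\langle P_{T-s}h,\xi^x_s\rangle$ is a martingale. By (\ref{rate}) and the inequality $(P_{T-s}h)^2\leq P_{T-s}(h^2)$,
$$\EE\big[\langle h,\xi^x_T\rangle^2\big]\leq(1+T)(P_T+PP_T)(h^2)(x)\leq CTr^{-4},$$
where we used $h\leq G$ and (\ref{local}). The same bounds hold with $x$ and $y$ exchanged. Therefore
\begin{equation}\label{step2}
\PP(Y_xY_y\geq1)=\EE[Y_xY_y]+O(r^{-9/2}).
\end{equation}

A pair of independent walks killed on meeting has a symmetric transition kernel. So $\sum_yp(x,y)\PP(a\in\xi^x_T,b\in\xi^y_T)=K_T(a-x,b-x)$, and
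$$\sum_yp(x,y)\EE[Y_xY_y]=\sum_{a\neq b}K_T(a-x,b-x)\EE[Z_aZ_b].$$
If $a\neq b$ both lie within distance $r/2$ of $x$, then $\EE[Z_aZ_b]\leq Cr^{-4}$. The remaining pairs have mass at most $Ce^{-c\sqrt r}$ under both $K_T$ and $p_T\otimes p_T$. By Lemma \ref{lempair}, the last sum therefore equals $\gamma\Sigma+O(r^{-4-3/8})$, where
$$\Sigma:=\sum_{a\neq b}p_T(a-x)p_T(b-x)\EE[Z_aZ_b].$$
Lemma \ref{lemneg} bounds $\Sigma$ from above and Jensen's inequality bounds it from below:
$$(P_Th(x))^2-\sum_ap_T(a-x)^2h(a)\leq\Sigma\leq(P_Th(x))^2.$$
The subtracted sum is at most $CT^{-2}r^{-2}=Cr^{-5}$. Also, by Lemma \ref{lemapriori} and (\ref{local}),
$$P_Th(x)-h(x)=\int_0^TP_sLh(x)ds=O(r^{-5/2}).$$
Hence $\Sigma=h(x)^2+O(r^{-9/2})$. Together with (\ref{heq}), (\ref{step1}) and (\ref{step2}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thhit}]
For $j\in\{1,3/2\}$ and $b\geq0$, put $w_{j,b}(x):=|x|^{-2}(\log|x|+b)^{-j}$. For a smooth function $H$, the Laplacian in $\mathbb R^4$ satisfies
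\begin{equation}\label{lap}
\Delta\big(|x|^{-2}H(\log|x|)\big)=|x|^{-4}(H''-2H')(\log|x|).
\end{equation}
Since $L$ agrees with $\frac18\Delta$ up to fourth derivatives, as $|x|\to\infty$,
\begin{equation}\label{Lw}
Lw_{j,b}(x)=\Big(\frac j4+o(1)\Big)|x|^{-4}(\log|x|+b)^{-j-1}.
\end{equation}
This holds uniformly in $0\leq b\leq b_0\log|x|$, for any fixed $b_0$.

For the upper bound, fix $a>1/(4\gamma)$ and let $w=aw_{1,0}+a'w_{3/2,0}$ with $a'\geq0$. We have $a/4<\gamma a^2$ and $3/8<2\gamma a$. So by (\ref{Lw}) there is $r_0$, independent of $a'$, such that
$$Lw(x)+C_0|x|^{-17/4}<\gamma w(x)^2,\qquad|x|\geq r_0.$$
Choose $a'$ so large that $w\geq h$ on the shell $\{r_0-1\leq|x|<r_0\}$. Suppose that $h-w$ is positive somewhere in $\{|x|\geq r_0-1\}$. Since it tends to $0$ at infinity, it has a positive maximum on this set, at a point with $|x|\geq r_0$. There $L(h-w)\leq0$. But Proposition \ref{propeq} gives $L(h-w)>\gamma(h^2-w^2)>0$ at that point, a contradiction. Hence $\limsup|x|^2\log|x|\,h(x)\leq a$.

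For the lower bound, fix $0<a<1/(4\gamma)$ and let $w=aw_{1,b}$ with $b=b_0\log r_0$. By Lemma \ref{lemapriori}, we can choose $b_0$ so that $w\leq h$ on the shell, for all large $r_0$. By (\ref{Lw}), for $r_0$ large we have $Lw>\gamma w^2+C_0|x|^{-17/4}$ on $\{|x|\geq r_0\}$. The same argument shows that $w-h$ has no positive maximum. Hence $\liminf|x|^2\log|x|\,h(x)\geq a$.
\end{proof}

The following consequence is what we need in Section \ref{secpers}. A bound of this type also underlies the lower bound in (\ref{bcg}).

\begin{corollary}\label{corN}
There is a constant $C_1$ such that for $\tau\geq4$,
$$\EE[N_\tau]=\sum_xh_\tau(x)\leq C_1\frac{\tau}{\log\tau}.$$
\end{corollary}
\begin{proof}
Let $\omega:=1-\chi(\cdot/\sqrt\tau)$. Then $\omega(0)=0$ and $|L\omega|\leq C\tau^{-1}\ind_{B(\sqrt\tau)}$. Note that $\sum_xh_s(x)\leq1+s$, since $N_s$ increases only at rings at the origin. By (\ref{heq}),
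$$\langle\omega,h_\tau\rangle\leq\int_0^\tau\langle L\omega,h_s\rangle ds\leq C\sum_{x\in B(\sqrt\tau)}h(x).$$
The same bound holds for $\langle1-\omega,h_\tau\rangle$. By Theorem \ref{thhit}, the last sum is $O(\tau/\log\tau)$.
\end{proof}

\section{Proof of Theorem \ref{thldp}: Large Deviations Of The Occupation Time}\label{secldp}

The cheapest way to change $A_t$ is to change the density gradually, on a logarithmic scale, between distance $\sqrt t$ and the origin. We therefore set
$$R:=\frac{\sqrt t}{\log t},\qquad\ell:=\log R,\qquad n:=\frac t\ell,\qquad\kappa:=\frac{8\gamma}{\pi^2},$$
and
$$J(\alpha):=\frac1\kappa\big(\arcsin\sqrt\alpha-\arcsin\sqrt\rho\big)^2.$$
Since $n\sim2t/\log t$ and $I=2J$, we must prove a large deviation principle with speed $n$ and rate function $J$. Define
$$\sigma_x:=\min\Big\{1,\frac{\log(|x|\vee1)}{\ell}\Big\},\qquad m(x):=\frac{\ind_{\{1\leq|x|\leq R\}}}{2\pi^2\ell|x|^4}.$$
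The unit sphere of $\mathbb R^4$ has area $2\pi^2$. Hence, for Lipschitz $F$ and uniformly in $x$,
\begin{equation}\label{riem}
\sum_{|y|>|x|}m(y)F(\sigma_y)=\int_{\sigma_x}^1F(\sigma)d\sigma+O(1/\ell).
\end{equation}

A \emph{profile} is a smooth function $\vartheta:[0,1]\to(0,\pi/2)$ with $\vartheta(1)=\arcsin\sqrt\rho$. Given a profile, put
$$U:=\sin^2\vartheta,\qquad\phi:=-\frac{2\vartheta'}{\kappa\sin2\vartheta}.$$
Direct computation gives
\begin{equation}\label{ode}
U'=-2\kappa\phi U(1-U),\qquad\mathcal J(\vartheta):=\frac1\kappa\int_0^1(\vartheta')^2=\kappa\int_0^1\phi^2U(1-U).
\end{equation}
When $U$, $\phi$ or $\phi'$ is used as a function on $\ZZ^4$, it is evaluated at $\sigma_x$. In this section, constants may depend on $\vartheta$, but not on $t$ or on the parameter $T$ below. Our tilt is
$$f(x):=\ell^{-1}\phi(\sigma_x)G(x)\chi(x/R).$$

\begin{lemma}\label{lemf}
(i) We have $\|f\|_\infty\leq C/\ell$, $\|f\|_1\leq CR^2/\ell$, $\sum_x|f(x)|^3\leq C/\ell^3$ and
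$$\Big\|\ell f^2-\frac8{\pi^2}m\phi^2\Big\|_1\leq\frac C\ell.$$
(ii) There is a function $\psi$ with $|\psi|\leq CR^{-4}\ind_{B(R)}$ such that
$$\big\|\ell Lf+\phi(0)\delta_0+m\phi'-\psi\big\|_1\leq C/\ell.$$
(iii) Uniformly in $x$ and in functions $g$ with $|g|\leq1$,
$$G*(fg)(x)=\frac8{\pi^2}\sum_{|y|>|x|}m(y)\phi(\sigma_y)g(y)+O(1/\ell).$$
The same holds with $|f|,|\phi|$ in place of $f,\phi$. In particular, $G*|f|\leq C$.
\end{lemma}
\begin{proof}
Part (i) follows from (\ref{green}). The cutoff region $R/4\leq|x|\leq R$ has $m$-mass $O(1/\ell)$.

For (ii), write $\Phi(x)=\phi(\sigma_x)\chi(x/R)$. Then
$$\ell Lf(x)=-\phi(0)\delta_0(x)+\sum_yp(x,y)(\Phi(y)-\Phi(x))G(y).$$
For $|x|<3$ the last sum is $O(1/\ell)$. For $3\leq|x|\leq R/4-1$, the derivatives of $\Phi$ of order $k\geq1$ are $O(\ell^{-1}|x|^{-k})$. By (\ref{green}), Taylor's formula and (\ref{lap}), the sum then equals
$$\frac1{4\pi^2|x|^4}\Big(\frac{\phi''(\sigma_x)}{\ell^2}-\frac{2\phi'(\sigma_x)}\ell\Big)+O(\ell^{-1}|x|^{-5}).$$
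This is $-m\phi'$ up to an error of $\ell^1$-norm $O(1/\ell)$. For $R/4-1<|x|\leq R$, the same expansion shows that the sum is $O(R^{-4})$, and so is $m\phi'$. We absorb both into $\psi$.

For (iii), we have $\sum_{|y|\leq2|x|}G(x-y)G(y)\leq C$ and $\sum_{|x|<|y|\leq2|x|}m(y)\leq C/\ell$. For $|y|>2|x|$,
$$G(x-y)G(y)=\frac4{\pi^4|y|^4}+O\Big(\frac{1+|x|}{|y|^5}\Big),$$
and these errors have a bounded sum. The cutoff again contributes $O(1/\ell)$.
\end{proof}

Let $\QQ$ be the law under which $\eta_0$ is distributed as under $\PP_\rho$, while the clock $(x,y)$ rings at rate $p(x,y)e^{f(x)(\eta_{s-}(y)-\eta_{s-}(x))}$. Only finitely many clocks are modified. The density of $\QQ$ with respect to $\PP_\rho$ on $\F_t$ is
\begin{equation}\label{dens}
\mathcal M_t=\exp\Big\{\langle f,\eta_t-\eta_0\rangle-\int_0^t\sum_{x,y}p(x,y)\big(e^{f(x)(\eta_s(y)-\eta_s(x))}-1\big)ds\Big\}.
\end{equation}

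Fix $T\geq4$, and write $\Gamma_s(x):=\Gamma(x,\eta_s)$ and $v_s:=P_T\eta_s$. Below, $o(1)$ denotes a quantity bounded by a deterministic function of $t$ and $T$ that tends to $0$ as $t\to\infty$ with $T$ fixed. The next lemma replaces the flip rate by a function of the local density $v_s$.

\begin{lemma}\label{lemloc}
Under both $\PP_\rho$ and $\QQ$, uniformly in $s$ and $x$,
\begin{align}
\eta_{s+T}(x)&=v_s(x)+D'_s(x)+o(1),\label{loc1}\\
\Gamma_{s+T}(x)&=2\gamma v_s(x)(1-v_s(x))+D_s(x)+O(T^{-1/4})+o(1).\label{loc2}
\end{align}
Here $D_s(x)$ and $D'_s(x)$ are $\F_{s+T}$-measurable, are bounded by $1$, and have conditional mean zero given $\F_s$ under the measure considered.
\end{lemma}
\begin{proof}
Let $D'_s(x)$ and $D_s(x)$ be the left sides minus their conditional expectations given $\F_s$. Under $\PP_\rho$, tracing the ancestral lines shows that these conditional expectations are $v_s(x)$ and
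$$\sum_{a,b}K_T(a,b)\ind_{\{\eta_s(x+a)\neq\eta_s(x+b)\}}.$$
So (\ref{loc1}) holds, and (\ref{loc2}) follows from Lemma \ref{lempair}.

To pass to $\QQ$, let $F_r(\eta)$ be the expectation of $\eta_r(x)$, or of $\Gamma_r(x)$, for the voter model started from $\eta$. Flipping $\eta(z)$ changes $F_r$ by at most the probability that one of the one or two relevant ancestral lines ends at $z$. The sum of these changes over $z$ is at most $2$. The flip rates under the two measures differ by $O(1/\ell)$ at each site. Hence $r\mapsto F_{T-r}(\eta_{s+r})$, which is a $\PP_\rho$-martingale, has drift $O(1/\ell)$ under $\QQ$. The conditional expectations therefore change by $O(T/\ell)$.
\end{proof}

We first prove the upper bound.

\begin{proposition}\label{propup}
If $\alpha\in(\rho,1)$, then
$$\limsup_{t\to\infty}n^{-1}\log\PP_\rho(A_t\geq\alpha)\leq-J(\alpha).$$
If $\alpha\in(0,\rho)$, the same bound holds for $\PP_\rho(A_t\leq\alpha)$.
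\end{proposition}
\begin{proof}
Take the affine profile with $U(0)=\alpha$. Then $\mathcal J(\vartheta)=J(\alpha)$, the number $\phi(0)$ has the sign of $\alpha-\rho$, and
\begin{equation}\label{euler}
\phi'=\kappa\phi^2\cos2\vartheta=\kappa\phi^2(1-2U).
\end{equation}
Expand the exponential inside (\ref{dens}). By Lemma \ref{lemf}(i) and $\sum_xLf(x)=0$,
$$\log\mathcal M_t=-\int_0^t\Big[\langle Lf,\eta_s-\rho\rangle+\frac12\langle f^2,\Gamma_s\rangle\Big]ds+o(n).$$
We now use Lemma \ref{lemf}(i) and (ii), and make two replacements. First, $\langle m\phi',\eta_s\rangle$ may be replaced by $\langle m\phi',v_s\rangle$, because
$$\|P_T(m\phi')-m\phi'\|_1\leq T\|L(m\phi')\|_1\leq CT/\ell.$$
Second, $\Gamma_s$ may be replaced by $\Gamma_{s+T}$ in the time average, after which we apply (\ref{loc2}). The result is
\begin{align}
\frac1n\log\mathcal M_t={}&\frac1t\int_0^t\big\langle m,\ \phi'(v_s-\rho)-\kappa\phi^2v_s(1-v_s)\big\rangle ds\notag\\
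&+\phi(0)(A_t-\rho)-X_t-X'_t+O(T^{-1/4})+o(1),\label{expand}
\end{align}
where
$$X_t:=\frac1t\int_0^t\langle\psi,\eta_s-\rho\rangle ds,\qquad X'_t:=\frac4{\pi^2t}\int_0^t\langle m\phi^2,D_s\rangle ds.$$

By (\ref{euler}), the convex function $u\mapsto\phi'(u-\rho)-\kappa\phi^2u(1-u)$ is smallest at $u=U$. Integration by parts and (\ref{ode}) give
$$\int_0^1\big[\phi'(U-\rho)-\kappa\phi^2U(1-U)\big]=-\phi(0)(\alpha-\rho)+J(\alpha).$$
So (\ref{riem}) and (\ref{expand}) imply
\begin{equation}\label{lowM}
\frac1n\log\mathcal M_t\geq J(\alpha)+\phi(0)(A_t-\alpha)-X_t-X'_t-CT^{-1/4}-o(1).
\end{equation}

We claim that for small $\varepsilon>0$ and large $t$,
\begin{equation}\label{super}
\PP_\rho(X'_t>\varepsilon)\leq e^{-c\varepsilon^2t/T},\qquad\PP_\rho(X_t>\varepsilon)\leq e^{-c\varepsilon^2t/\log\ell}.
\end{equation}
For each $r\in[0,T)$, the variables $\langle m\phi^2,D_{r+kT}\rangle$, $k\geq0$, are bounded martingale differences. The Azuma--Hoeffding estimate, followed by Jensen's inequality in $r$, gives $\EE_\rho[e^{\lambda tX'_t}]\leq e^{C\lambda^2Tt}$ for $t\geq T$. This proves the first bound.

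For the second, let $\lambda\in(0,1)$ and $g_s:=\lambda\int_0^{t-s}P_r\psi\,dr$. Then $\|g_s\|_\infty\leq CR^{-2}\leq1$, and
$$\|g_s\|_2^2\leq C\lambda^2\int_0^t\!\!\int_0^t\min\{R^{-4},(r+r')^{-2}\}\,dr\,dr'\leq C\lambda^2\log\ell.$$
The martingale $\langle g_s,\eta_s-\rho\rangle+\lambda\int_0^s\langle\psi,\eta_r-\rho\rangle dr$ starts at $\langle g_0,\eta_0-\rho\rangle$ and ends at $\lambda tX_t$. Its jumps are $\pm g_s(x)$, each occurring at rate at most $1$. We use $e^z-1-z\leq z^2$ for $|z|\leq1$, and Hoeffding's lemma for the independent initial opinions. This gives
$$\log\EE_\rho[e^{\lambda tX_t}]\leq\|g_0\|_2^2+\int_0^t\|g_s\|_2^2ds\leq C\lambda^2t\log\ell.$$
Taking $\lambda=c\varepsilon/\log\ell$ proves (\ref{super}).

Both probabilities in (\ref{super}) are smaller than $e^{-Kn}$ for every fixed $K$ and large $t$. On the event in the proposition we have $\phi(0)(A_t-\alpha)\geq0$. Since $\EE_\rho[\mathcal M_t]=1$, Markov's inequality and (\ref{lowM}) bound the upper limit by $-J(\alpha)+2\varepsilon+CT^{-1/4}$. Let $\varepsilon\to0$ and $T\to\infty$.
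\end{proof}

For the lower bound, we show that the system follows the profile $U$ under $\QQ$. Let $\mathcal H_t:=\EE_\QQ[\log\mathcal M_t]$ be the relative entropy on $\F_t$.

\begin{proposition}\label{proptilt}
For every profile, as $t\to\infty$:

\noindent(i) $\sup_x\big|\frac1t\int_0^t\EE_\QQ[\eta_s(x)]ds-U(\sigma_x)\big|\to0$;

\noindent(ii) $\EE_\QQ|A_t-U(0)|\to0$;

\noindent(iii) $\mathcal H_t/n\to\mathcal J(\vartheta)$.
\end{proposition}
\begin{proof}
Under $\QQ$, the drift of $\eta_s(x)$ is $L\eta_s(x)+f(x)\Gamma_s(x)+O(f(x)^2)$, and all flip rates are at most $2$. Since $G*f^2\leq G(0)\|f\|_2^2\leq C/\ell$, Duhamel's formula gives
$$v_s(x)=P_{T+s}\eta_0(x)+\int_0^sP_{T+s-r}(f\Gamma_r)(x)dr+M_s(x)+o(1).$$
The stochastic integral $M_s(x)$ has second moment at most $2\int_T^\infty\|p_r\|_2^2dr\leq C/T$. The first term has mean $\rho$ and variance at most $C/T^2$.

Shifting time by $T$, we see that the integral differs from $\int_0^sP_{s-r}(f\Gamma_{r+T})(x)dr$ by at most $2T\|f\|_\infty=o(1)$. We insert (\ref{loc2}) into this expression. The variables $D_r(y)$ and $D_{r'}(y')$ are orthogonal when $|r-r'|\geq T$. Hence
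$$\EE_\QQ\Big[\Big(\int_0^sP_{s-r}(fD_r)(x)dr\Big)^2\Big]\leq2T\|f\|_\infty\,G*|f|(x)=o(1).$$
Using $G*|f|\leq C$ for the other errors, we obtain, uniformly in $s$ and $x$,
\begin{equation}\label{mild}
\EE_\QQ\Big|v_s(x)-\rho-2\gamma\int_0^sP_{s-r}\big(fv_r(1-v_r)\big)(x)dr\Big|\leq CT^{-1/4}+o(1).
\end{equation}

The profile nearly solves the same equation. Indeed, (\ref{ode}), (\ref{riem}) and Lemma \ref{lemf}(iii) give
$$U(\sigma_x)-\rho=2\kappa\int_{\sigma_x}^1\phi U(1-U)=2\gamma\,G*\big(fU(1-U)\big)(x)+O(1/\ell).$$
For $s\geq R^2$ we have $\int_s^\infty P_r|f|\,dr\leq C\|f\|_1/s\leq C/\ell$. So for such $s$,
\begin{equation}\label{mildU}
U(\sigma_x)-\rho-2\gamma\int_0^sP_{s-r}\big(fU(1-U)\big)(x)dr=O(1/\ell).
\end{equation}

Put $e(x):=\frac1t\int_0^t\EE_\QQ|v_s(x)-U(\sigma_x)|ds$. Subtract (\ref{mildU}) from (\ref{mild}) and average over $s$. The times $s<R^2$ contribute $o(1)$, and $u\mapsto u(1-u)$ is $1$-Lipschitz on $[0,1]$. By Lemma \ref{lemf}(iii),
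\begin{align*}
e(x)&\leq CT^{-1/4}+o(1)+2\gamma\,G*(|f|e)(x)\\
&\leq CT^{-1/4}+o(1)+C\sum_{|y|>|x|}m(y)e(y).
\end{align*}
We apply the discrete Gronwall inequality in order of decreasing radius. Since $\|m\|_1\leq C$, it yields
\begin{equation}\label{gron}
\sup_xe(x)\leq CT^{-1/4}+o(1).
\end{equation}

The quantities in (i)--(iii) do not depend on $T$, so it suffices to establish each limit up to an error $O(T^{-1/4})$. Part (i) follows from (\ref{loc1}) and (\ref{gron}). So does (ii), because $t^{-1}\int_0^tD'_s(0)ds$ has second moment at most $2T/t$. For (iii), the expansion $ze^z-e^z+1=z^2/2+O(|z|^3)$ gives
$$\mathcal H_t=\frac12\int_0^t\EE_\QQ\langle f^2,\Gamma_s\rangle ds+O(t/\ell^3).$$
By Lemma \ref{lemf}(i), (\ref{loc2}) and (\ref{gron}),
$$\mathcal H_t/n=\kappa\big\langle m,\phi^2U(1-U)\big\rangle+O(T^{-1/4})+o(1).$$
Now use (\ref{riem}) and (\ref{ode}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thldp}]
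The function $J$ is continuous, decreases on $[0,\rho]$ and increases on $[\rho,1]$. So the upper bound for closed sets follows from Proposition \ref{propup}.

For the lower bound we use the entropy inequality: for $E\in\F_t$ with $\QQ(E)>0$,
\begin{equation}\label{entropy}
\log\PP_\rho(E)\geq-\frac{\mathcal H_t+\log2}{\QQ(E)}.
\end{equation}
Let $\alpha\in O\cap(0,1)$, and take the affine profile with $U(0)=\alpha$. By Proposition \ref{proptilt}, $\QQ(A_t\in O)\to1$ and $\mathcal H_t/n\to J(\alpha)$. Hence $\liminf n^{-1}\log\PP_\rho(A_t\in O)\geq-J(\alpha)$. By continuity, the infimum of $J$ over $O\cap(0,1)$ equals its infimum over $O$.
\end{proof}

\section{Proof of Theorem \ref{thpers}: Persistence Probability}\label{secpers}

We keep the notation of Section \ref{secldp}. Let
$$N^1_t:=\#\{x:\ \eta_0(x)=1\text{ and }0\in\xi^x_s\text{ for some }s\leq t\}$$
be the number of families of $1$'s that reach the origin by time $t$. The persistence event is $\{N_t^1=0\}$. We first show that making $N^1_t$ small costs no more than making $A_t$ small. This is the step modelled on \cite{Zhang}.

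\begin{proposition}\label{propfew}
For every $\rho\in(0,1)$ and $\delta>0$,
$$\liminf_{t\to\infty}\frac1n\log\PP_\rho(N^1_t\leq\delta n)\geq-\frac1\kappa\big(\arcsin\sqrt\rho\big)^2.$$
\end{proposition}
\begin{proof}
Fix $\beta\in(0,1/2)$ and $\alpha\in(0,\rho)$. Choose a nondecreasing profile with $U=\alpha$ on $[0,\beta]$ and $\vartheta'\leq(1-2\beta)^{-1}\arcsin\sqrt\rho$. Then
\begin{equation}\label{cost}
\mathcal J(\vartheta)\leq\frac{(\arcsin\sqrt\rho)^2}{\kappa(1-2\beta)}.
\end{equation}
Put $\tau:=R^\beta$. The tilt $f$ vanishes on $B(\tau)$. So under $\QQ$ the clocks $(x,y)$ with $x\in B(\tau)$, which we call inner clocks, have their original constant rates. After any time $s$ they are therefore independent Poisson processes, independent of $\F_s$.

Let $W_s$ be the number of sites $x$ such that $\eta_s(x)=1$ and $(x,s)$ lies on the ancestral line of $(0,r)$ for some $r\in[s,s+\tau]$. We split these sites according to whether such a line stays in $B(\tau)$ during $[s,r]$.

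For $x\in B(\tau)$, the event that $(x,s)$ is reached by such a line staying in $B(\tau)$ is determined by the inner clocks on $(s,s+\tau]$. It is therefore independent of $\eta_s$, and its probability is at most $h_\tau(x)$. The number of remaining sites is at most the number of rings at the origin in $(s,s+\tau]$ whose line leaves $B(\tau)$ before it gets back to time $s$. This number is also determined by the inner clocks, and it has the law of $V(\tau,\tau)$. By Lemma \ref{lemdisp},
\begin{equation}\label{window}
\EE_\QQ[W_s]\leq\sum_{x\in B(\tau)}h_\tau(x)\,\EE_\QQ[\eta_s(x)]+C\tau e^{-c\tau}.
\end{equation}

For each $r\in[0,\tau]$, the windows of length $\tau$ that start at $0$ and at the times $r+k\tau\leq t$, $k\geq0$, cover $[0,t]$. A family counted by $N^1_t$ visits the origin during one of these windows. It then contains a site counted by $W$ at the start of that window. Since the families are disjoint,
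$$N^1_t\leq W_0+\sum_{k\geq0:\ r+k\tau\leq t}W_{r+k\tau}.$$
We average this over $r$. Note that $\EE_\QQ[W_0]\leq1+\tau=o(n)$, and that $U(\sigma_x)=\alpha$ on $B(\tau)$. By (\ref{window}), Proposition \ref{proptilt}(i) and Corollary \ref{corN},
\begin{align*}
\EE_\QQ[N^1_t]&\leq o(n)+\frac1\tau\int_0^t\EE_\QQ[W_s]ds\\
&\leq o(n)+\frac t\tau(\alpha+o(1))\frac{C_1\tau}{\beta\ell}=\Big(\frac{C_1\alpha}\beta+o(1)\Big)n.
\end{align*}
The constant $C_1$ does not depend on the profile. For $\alpha<\beta\delta/C_1$, Markov's inequality, (\ref{entropy}), Proposition \ref{proptilt}(iii) and (\ref{cost}) now give
$$\liminf_{t\to\infty}\frac1n\log\PP_\rho(N^1_t\leq\delta n)\geq-\frac{(\arcsin\sqrt\rho)^2}{\kappa(1-2\beta)}\Big(1-\frac{C_1\alpha}{\beta\delta}\Big)^{-1}.$$
Let $\alpha\to0$ and then $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thpers}]
The persistence event implies $A_t=0$. So the upper bound follows from Theorem \ref{thldp} with $F=\{0\}$.

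For the lower bound, take $\rho'\in(\rho,1)$ and put $z:=1-\rho/\rho'\in(0,1)$. Under $\PP_{\rho'}$, given the clocks, $N^1_t$ is binomial with parameters $N_t$ and $\rho'$. Hence, for every $\delta>0$,
$$\EE\big[(1-\rho)^{N_t}\big]=\EE_{\rho'}\big[z^{N^1_t}\big]\geq z^{\delta n}\,\PP_{\rho'}(N^1_t\leq\delta n).$$
By (\ref{dual}) and Proposition \ref{propfew}, applied with density $\rho'$,
$$\liminf_{t\to\infty}\frac1n\log\PP_\rho\big(\eta_s(0)=0\text{ for all }s\leq t\big)\geq\delta\log z-\frac1\kappa\big(\arcsin\sqrt{\rho'}\big)^2.$$
Let $\delta\to0$ and then $\rho'\downarrow\rho$. Since $n\sim2t/\log t$ and $2/\kappa=\pi^2/(4\gamma)$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arratia} R. Arratia, Limiting point processes for rescalings of coalescing and annihilating random walks on $\ZZ^d$, Ann. Probab. 9 (1981) 909--936.

\bibitem{BFK} E. Ben-Naim, L. Frachebourg, P. L. Krapivsky, Coarsening and persistence in the voter model, Phys. Rev. E 53 (1996) 3078--3087.

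\bibitem{BK1} J. van den Berg, H. Kesten, Asymptotic density in a coalescing random walk model, Ann. Probab. 28 (2000) 303--352.

\bibitem{BK2} J. van den Berg, H. Kesten, Randomly coalescing random walk in dimension $\geq3$, in: In and Out of Equilibrium, Progr. Probab. 51, Birkh\"auser, 2002, 1--45.

\bibitem{BCG} M. Bramson, J. T. Cox, D. Griffeath, Occupation time large deviations of the voter model, Probab. Theory Related Fields 77 (1988) 401--413.

\bibitem{BCL} M. Bramson, J. T. Cox, J.-F. Le Gall, Super-Brownian limits of voter model clusters, Ann. Probab. 29 (2001) 1001--1032.

\bibitem{CLL} C.-C. Chang, C. Landim, T.-Y. Lee, Occupation time large deviations of two-dimensional symmetric simple exclusion process, Ann. Probab. 32 (2004) 661--691.

\bibitem{ChenLin} X. Chen, S. Lin, Yaglom theorem for critical branching random walk on $\ZZ^d$, arXiv:2512.24047.

\bibitem{CDP} J. T. Cox, R. Durrett, E. A. Perkins, Rescaled voter models converge to super-Brownian motion, Ann. Probab. 28 (2000) 185--234.

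\bibitem{CG} J. T. Cox, D. Griffeath, Occupation time limit theorems for the voter model, Ann. Probab. 11 (1983) 876--893.

\bibitem{HG} M. Howard, C. Godr\`eche, Persistence in the voter model: continuum reaction-diffusion approach, J. Phys. A 31 (1998) L209--L215.

\bibitem{IL} I. Iscoe, T.-Y. Lee, Large deviations for occupation times of measure-valued branching Brownian motions, Stochastics Stochastics Rep. 45 (1993) 177--209.

\bibitem{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, Comm. Pure Appl. Math. 42 (1989) 115--137.

\bibitem{LL} G. F. Lawler, V. Limic, Random Walk: A Modern Introduction, Cambridge University Press, 2010.

\bibitem{Liggett} T. M. Liggett, Stochastic Interacting Systems: Contact, Voter and Exclusion Processes, Springer, 1999.

\bibitem{MM} G. Maillard, T. Mountford, Large deviations for voter model occupation times in two dimensions, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009) 577--588.

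\bibitem{Merle} M. Merle, Hitting probability of a distant point for the voter model started with a single 1, Ann. Probab. 36 (2008) 807--861.

\bibitem{Zhang} S. Zhang, On empty balls of critical 2-dimensional branching random walks, arXiv preprint, 2025.

\bibitem{Zhu} Q. Zhu, On the critical branching random walk III: the critical dimension, Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021) 73--93.

\end{thebibliography}

\end{document}
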